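# There Is No Algorithm for the Linking Number of a Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Linking Number problem asks whether a graph $G$ can be embedded in 3-space so that no more than $k$ disjoint cycles are pairwise linked. Like Planar Diameter Improvement, it is solvable in cubic time for each fixed value of the parameter, by a nonconstructive appeal to the Graph Minors series. We prove that Linking Number is undecidable when $k$ is part of the input. Thus its cubic-time algorithms cannot be made uniform, and its minor obstructions cannot be computed from $k$. Moreover, if ZFC is consistent, then for every sufficiently large fixed $k$, no algorithm for the problem can be proved correct in ZFC.

## 1 Introduction

A parameterized graph problem is *minor-closed* if, for each value of the parameter, its Yes-instances are closed under taking minors. By the work of Robertson and Seymour [20], such a problem has a cubic-time algorithm for each parameter value. The algorithm depends on a finite list of obstructions that the proof does not supply. Since Fellows and Langston [12] drew attention to this phenomenon, a recurring question has been whether these separate algorithms can be replaced by a single, *uniform* one.

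For many problems the answer is positive. Examples are treewidth, genus, and vertex deletion to a class with known obstructions (see [1]). On the negative side, obstructions cannot be computed from a Turing machine [13] or a monadic second-order sentence [8] describing a minor-closed class. These negative results use classes built for the purpose, and say nothing about the concrete problems that raised the question.

Two such problems have served as standard examples [11]. The first is Planar Diameter Improvement, where edges are to be added to a planar graph so that it stays planar and its diameter becomes at most $D$. Cohen, Gonçalves, Kim, Paul, Sau, Thilikos, and Weller [5] solved its outerplanar analogue and asked for an explicit algorithm in the planar case. Lokshtanov, de Oliveira Oliveira, and Saurabh [16] later gave an explicit XP-algorithm for embedded inputs.

This paper is about the second example. Two disjoint cycles of a graph embedded in 3-space are *split* if some 2-sphere separates them, and *linked* otherwise. Let $\mathbf{link}(G)$ be the minimum, over all embeddings of $G$, of the largest size of a family of disjoint, pairwise linked cycles. An instance of Linking Number consists of a graph $G$ and an integer $k$, and the question is whether $\mathbf{link}(G)\le k$. The problem goes back to Fellows and Langston (see [11, 12]), and we use its pairwise formulation from [9, Chapter 6]. Asking only that the family as a whole be non-split gives a different parameter, which we do not consider.

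Linking Number is minor-closed, since an edge can be contracted inside an embedding. Robertson, Seymour, and Thomas [21] determined the obstructions for $k=1$, and Flapan, Mellor, and Naimi [14] showed that $\mathbf{link}(K_n)$ tends to infinity. To our knowledge, no algorithm of any running time was known for general $k$.

**Our results.** We show that no such algorithm exists (Theorem 2). Hence nonuniformity is unavoidable for one of the original applications of the Graph Minors series. For large fixed $k$, the algorithms that do exist cannot be proved correct in ZFC, provided that ZFC is consistent (Corollary 2).

We reduce from Hilbert's tenth problem, and there are two difficulties. First, intrinsic linking forces some linking numbers to be nonzero, but does not force them to be $\pm1$. Equations between linking numbers therefore come without a unit, and we recover integrality from linking in an infinite cyclic cover. Second, the problem concerns *all* families of cycles, while a reduction needs to constrain a chosen list of pairs. We overcome this with a graph on a Möbius band whose largest linked families are rigid.

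**Further research.** Our threshold on $k$ is very large, and we do not know an explicit algorithm for $k=2$. Our method does not address knotless embeddability, which has no parameter in which to encode an instance. It would also be interesting to approximate $\mathbf{link}(G)$ by an explicit algorithm.

## 2 Description of the reduction

Subsection 2.1 translates Diophantine equations into equations in groups. Subsection 2.2 expresses these by requiring prescribed pairs of cycles to be split. Subsection 2.3 encodes the list of pairs by disjoint paths, and Subsection 2.4 builds the instance of Linking Number.

**Some notation.** All embeddings are piecewise linear, in $S^3=\mathbb R^3\cup\{\infty\}$. We allow parallel edges, since subdividing edges affects none of our notions. We write $\operatorname{lk}(a,b)$ for the usual integer linking number of disjoint oriented cycles. It is bilinear and vanishes on split pairs. For a rational function $D(x)$, let $\overline D(x)=D(x^{-1})$.

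We use the following three results.

**Fact 1** (Matiyasevich [18]). *It is undecidable whether a finite system $\Sigma$ of equations of the forms $n_i=1$, $n_i+n_j=n_k$, and $n_in_j=n_k$ has a solution in integers.*

**Fact 2** (Conway and Gordon [7], Sachs [22]). *Every embedding of $K_6$ contains two disjoint triangles with odd linking number.*

**Fact 3** (Razborov and Viola [19]). *There is an integer $\beta$ with the following property. Let $P$ be a multilinear quadratic polynomial with integer coefficients that contains $L$ quadratic monomials on pairwise disjoint sets of variables. Then $P$ vanishes at a uniformly random $0/1$ point with probability at most $\beta L^{-1/16}$.*

### 2.1 Reducing Diophantine equations to equations in groups

We work with two groups, each equipped with two homomorphisms $\varphi,\psi$ to $\mathbb Z$. The first is the free group $F(s,t)$, where $\varphi$ and $\psi$ are the exponent sums of $s$ and $t$.

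For the second, let $\mathcal O$ be the ring of fractions $P/Q$ with $P,Q\in\mathbb Z[x,x^{-1}]$ and $Q(1)=\pm1$. An element of $\mathcal O$ has no pole at a root of unity of prime power order $q>1$. Otherwise the cyclotomic polynomial $\Phi_q$ would divide $Q$, although $\Phi_q(1)$ is a prime. Let $\mathcal A$ be the group of pairs $g=(\varphi(g),D_g)\in\mathbb Z\times\mathcal O$, with multiplication given by
$$\varphi(gh)=\varphi(g)+\varphi(h),\qquad D_{gh}=D_g+x^{\varphi(g)}D_h .$$
We set $\psi(g)=D_g(1)$.

Given group elements $g_1,\dots,g_r$ and $W\subseteq\{1,\dots,r\}$, let $g_W$ be the product of the $g_i$ with $i\in W$, in increasing order. A *word system* consists of three families $\mathcal R,\mathcal S,\mathcal T$ of such sets, with $\emptyset\in\mathcal R\subseteq\mathcal S\cap\mathcal T$. A *solution* is a tuple $g_1,\dots,g_r$ such that
$$g_W=1\ \ (W\in\mathcal R),\qquad \varphi(g_W)=0\ \ (W\in\mathcal S),\qquad \psi(g_W)=0\ \ (W\in\mathcal T).$$

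The next lemma expresses multiplication by commutation, as done by Büchi and Senger [3] and by Ciobanu and Garreta [4]. For related encodings in $\mathbb Z\wr\mathbb Z$, see Dong [10].

**Lemma 1.** *From a system $\Sigma$ as in Fact 1, one can compute a word system with $\{2\}\in\mathcal S$ such that:*

*(a) If $\Sigma$ is solvable, then the word system has a solution in $F(s,t)$ with $g_1=s$ and $g_2=t$.*

*(b) If the word system has a solution in $\mathcal A$ in which $\varphi(g_1)\ne0$, $\psi(g_2)\neq0$, and $D_{g_2}+\overline{D_{g_2}}$ is constant, then $\Sigma$ is solvable.*

**Proof.** We first allow arbitrary words. Take variables $u=g_1$ and $v=g_2$, and require $\psi(u)=\varphi(v)=0$. Add the following conditions.

- For each unknown $n_i$, take variables $a_i,h_i$ with $[a_i,u]=[h_i,vu]=1$ and $\varphi(a_i)=\varphi(h_i)$.
- For each equation $n_i=1$, require $\varphi(a_i)=\varphi(u)$.
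- For each equation $n_i+n_j=n_k$, require $\varphi(a_ia_j)=\varphi(a_k)$.
- For each equation $n_in_j=n_k$, take a variable $w$ with $[w,va_i]=1$, $\psi(w)=\psi(h_j)$, and $\varphi(w)=\varphi(a_k)$.

Each condition says that a word, or its image under $\varphi$ or $\psi$, is trivial. To bring the words into the form $g_W$, first add for each variable $g$ a variable $g'$ with $gg'=1$. Then replace each occurrence of $g^{-1}$ (resp. $g$) in the original words by a new variable $o$ with $go=1$ (resp. $g'o=1$), numbering these variables in order of occurrence. Finally, add $\emptyset$ to $\mathcal R$, add $\mathcal R$ to $\mathcal S$ and $\mathcal T$, and add $\{2\}$ to $\mathcal S$. These last conditions are redundant.

For (a), take $a_i=s^{n_i}$, $h_i=(ts)^{n_i}$, and $w=(ts^{n_i})^{n_j}$.

For (b), let $\tau=\varphi(u)$ and $\kappa=\psi(v)$. Commuting elements $g,h\in\mathcal A$ satisfy
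$$D_g\,(1-x^{\varphi(h)})=D_h\,(1-x^{\varphi(g)}). \tag{1}$$
Dividing by $1-x$ and setting $x=1$ gives
$$\psi(g)\varphi(h)=\psi(h)\varphi(g). \tag{2}$$

We show that $\tau$ divides $N_i:=\varphi(a_i)=\varphi(h_i)$. Let $q>1$ be a prime power dividing $\tau$, and let $\zeta$ be a root of unity of order $q$. Note that $\varphi(vu)=\tau$ and $D_{vu}=D_v+D_u$. Evaluating (1) at $\zeta$ for the pairs $(u,a_i)$ and $(vu,h_i)$, and subtracting, we get
$$D_v(\zeta)(1-\zeta^{N_i})=0 .$$
The constant $D_v+\overline{D_v}$ equals its value $2\kappa$ at $x=1$. Thus $D_v(\zeta)$ has real part $\kappa\ne0$, and $q$ divides $N_i$.

Hence the numbers $n_i=N_i/\tau$ are integers, and they satisfy the linear equations of $\Sigma$. Applying (2) to $(u,a_i)$ and $(vu,h_j)$ gives $\psi(a_i)=0$ and $\psi(h_j)=n_j\kappa$. Applying it to $(va_i,w)$ then gives $\kappa\cdot n_k\tau=n_j\kappa\cdot n_i\tau$, that is, $n_k=n_in_j$. $\square$

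### 2.2 Dealing with prescribed pairs of cycles

A *test system* consists of a graph $H$, two disjoint edges $e,f$, and a nonempty list of *tests*. A test is a pair $(a,b)$ of disjoint cycles with $e\in a$ and $f\in b$. The system is *satisfiable* if $H$ has an embedding in which all tests are split.

Let $K$ be obtained from the complete graph on $\{1,\dots,6\}$ by adding vertices $y,y'$ and edges $yy'$, $y1$, and $y'i$ for $2\le i\le6$. We call $yy'$ its *root*. A *choice* is a pair $(U,Z)$ where, for some $2\le i<j\le6$, the cycle $U$ is $y\,1\,i\,y'$ or $y\,1\,j\,i\,y'$, and $Z$ is the triangle on $\{2,\dots,6\}\setminus\{i,j\}$.

**Observation 1.** *In every embedding of $K$, some choice has nonzero linking number. In some embedding of $K$, every choice is a Hopf link or a trivial link.*

**Proof.** The two cycles $U$ belonging to $i,j$ differ by the triangle $1ij$, so the first statement follows from Fact 2. For the second, use straight edges in general position, with $y,y'$ very close to vertex $1$. Each $U$ is unknotted, as it has at most five edges. A quadrilateral $U$ lies in a thin ball around the edge $1i$, which misses $Z$. A pentagon $U$ forms with $Z$ the same link as the triangle $1ij$ does, and two straight triangles form a Hopf link or a trivial link. $\square$

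Fix the word system of Lemma 1. To build $H$, start with disjoint copies $K,K'$ of this graph, with roots $e,e'$, and an isolated edge $f$. For every choice $(U,Z_1)$ in $K$ and every choice $(V,Z_2)$ in $K'$, add a separate *necklace* as follows.

Take new triangles $Z_-,Z_+,Z_3,\dots,Z_r$. The *beads* of the necklace are
$$Z_-,\ V,\ Z_+,\ Z_1,\ Z_2,\ \dots,\ Z_r .$$
In each bead select an oriented edge, its *short side*, taking $e'$ for $V$. The other path between the ends of this edge is the *long side*. Orient $f$, and add new edges that join $f$ and the short sides, in the order above, into a cycle. Add a *shortcut* edge from the end of $f$ to the start of the short side of $Z_1$. Finally, join the ends of $e$ to the ends of $e'$ by two disjoint new edges.

We name the following cycles.

- For $\sigma,\gamma\in\{0,1\}$, the cycle $b(\sigma,\gamma,W)$ runs through $f$ and all the beads. It takes the long side of $Z_-$ and $Z_+$ if $\sigma=1$, of $V$ if $\gamma=1$, and of $Z_i$ if $i\in W$. Elsewhere it takes the short side.
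- The cycle $b^*$ is defined likewise, with long sides at $Z_-$ and $Z_1$ only.
- The cycle $d(W)$ runs through $f$, the shortcut, and $Z_1,\dots,Z_r$, taking the long side of $Z_i$ exactly when $i\in W$.
- The cycles $a_0$ and $a_1$ consist of $e$, the two edges joining it to $e'$, and the short and long side of $V$, respectively.

The tests of the necklace are:

1. $(U,d(W))$ for $W\in\mathcal S$;
2. $(a_0,d(W))$ and $(a_1,d(W))$ for $W\in\mathcal T$;
3. $(U,b^*)$, and $(U,b(\sigma,\gamma,W))$ for $W\in\mathcal R$ and all $\sigma,\gamma$;
4. $(U,b(0,\gamma,\{2\}))$ for $\gamma\in\{0,1\}$.

**Lemma 2.** *If $\Sigma$ is solvable, then this test system is satisfiable.*

**Proof.** Embed $K$, $K'$, and $f$ in disjoint balls, using Observation 1 for the first two. It suffices to add one necklace so that its own tests are split. Indeed, a small perturbation then makes the necklaces disjoint from each other and from the remaining edges of $K\cup K'$.

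We first build a model in $(\mathbb C\times\mathbb R)\cup\{\infty\}$. We write $\omega$ for the complex coordinate and call the real one the height.

- The cycle $U$ is the vertical line $\omega=-1$, together with $\infty$.
- The edge $f$, the short sides, and the edges between them run upwards along the line $\omega=0$.
- The edge returning from $Z_r$ to $f$, and the shortcut, lie in the plane $\operatorname{Re}\omega=0$. They leave the line $\omega=0$ horizontally and run vertically at $\omega=3\mathrm i$ and $\omega=-3\mathrm i$, respectively.
- The cycle $V$ bounds a flat L-shaped disk $E$. The horizontal section of $E$ is the real interval $[0,3]$ at the heights of $e'$, and $[1,3]$ from there to above $Z_r$.
- The edge $e$ lies on $U$ at the heights of $e'$, and is joined to $e'$ horizontally.

Let $P=\{|\omega|<2\}\setminus\{-1,1\}$. Choose simple loops $s,t$ in $P$ that are based at $0$ and otherwise lie in $\operatorname{Re}\omega<0$ and $\operatorname{Re}\omega>0$, respectively. The long side of each bead other than $V$ rises steadily, while $\omega$ follows a loop in $P$ that meets $0$ only at its ends. For $Z_-,Z_+,Z_1,Z_2$ we use the loops $s^{-1},s,s,t$. For $Z_i$ with $i\ge3$ we use a loop homotopic to the word $g_i(s,t)$ of Lemma 1(a).

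Each of $s,t$ can go around its puncture in either direction, or not at all. Choose them so that $\operatorname{lk}(U,Z_1)$ and $\operatorname{lk}(V,Z_2)$ have the same values as in the fixed embedding of $K\cup K'$. The links $U\cup Z_1$ and $V\cup Z_2$ are Hopf or trivial, and lie on opposite sides of $\operatorname{Re}\omega=0$. So a homeomorphism of $S^3$ carries $U,Z_1,V,Z_2,f$, with their vertices, from the model to the fixed embedding. It remains to check the tests in the model.

The part of $d(W)$ or $b(\sigma,\gamma,W)$ that passes through $Z_1,\dots,Z_r$ follows the loop $g_W(s,t)$. A null-homotopy of this loop in $\{|\omega|<2\}$ gives an isotopy that straightens this part and preserves heights.

For tests of type 1, the null-homotopy can avoid $-1$. It moves $d(W)$, away from $U$, to the cycle $d(\emptyset)$ in the plane $\operatorname{Re}\omega=0$.

For type 2, the null-homotopy can avoid $1$, so the isotopy avoids $a_0$ and $a_1$. Now $a_0$ bounds a flat rectangle, and $a_1$ bounds the union of this rectangle with $E$. Both disks miss $d(\emptyset)$.

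For type 3, the null-homotopy can avoid both punctures, so it moves $b(\sigma,\gamma,W)$ to $b(\sigma,\gamma,\emptyset)$. If $\gamma=1$, we then push the long side of $V$ across $E$ onto $e'$. If $\sigma=1$, the remaining loops $s^{-1}$ and $s$ cancel. They also cancel in $b^*$. In each case we reach, avoiding $U$, a cycle in the plane $\operatorname{Re}\omega=0$.

For type 4, the second cycle lies in $\operatorname{Re}\omega\ge0$, and is therefore split from $U$. $\square$

For the converse we recall the equivariant linking number (see [2, Section 3] and [6, Section 2]). Let $U$ be an oriented knot. Let $\widetilde X$ be the infinite cyclic cover of $S^3\setminus U$, with deck transformation $x$ corresponding to a meridian. The Alexander polynomial $\Delta$ annihilates $H_1(\widetilde X)$ and satisfies $\Delta(1)=\pm1$. Given 1-cycles $c_1,c_2$ in $\widetilde X$ with disjoint projections, choose a 2-chain $F$ with $\partial F=\Delta c_2$ and put
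$$\Lambda(c_1,c_2)=\frac1{\overline\Delta}\sum_{j\in\mathbb Z}(c_1\cdot x^jF)\,x^j\ \in\mathcal O, \tag{3}$$
where the dot denotes the intersection number. This value does not depend on $F$. It is $\mathbb Z[x,x^{-1}]$-linear in $c_1$ and satisfies $\Lambda(c_2,c_1)=\overline{\Lambda(c_1,c_2)}$. At $x=1$ it gives the linking number of the projections. The self-pairing used below is, up to an additive constant, the $\eta$-function of Kojima and Yamasaki [15].

**Lemma 3.** *If the test system is satisfiable, then $\Sigma$ is solvable.*

**Proof.** Fix an embedding in which all tests are split. Orient each bead along its long side. By Observation 1, some necklace has
$$\tau:=\operatorname{lk}(U,Z_1)\ne0\qquad\text{and}\qquad\kappa:=\operatorname{lk}(V,Z_2)\ne0 .$$
We use only this necklace, and write $\varphi=\operatorname{lk}(U,\cdot)$. The tests of $b^*$ and $b(\sigma,\gamma,\emptyset)$ give
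$$\varphi(V)=0,\qquad \varphi(Z_-)=-\tau,\qquad \varphi(Z_+)=\tau .$$

Fix a lift of $b(0,0,\emptyset)$ to $\widetilde X$. It is a closed curve. It determines a lift $\widetilde V$ of $V$, through the lift of $e'$, and a lift $\tilde o$ of the starting vertex $o$ of $Z_1$.

Let $Y$ be the subgraph formed by $Z_1,\dots,Z_r$ and the edges between them. Fix a chain $F$ with $\partial F=\Delta\widetilde V$, in general position with respect to the preimage of $Y$. For a loop $g$ in $Y$ based at $o$, define $D_g$ by formula (3), taking for $c_1$ the lifted path that starts at $\tilde o$. The lift of $gh$ is the lift of $g$ followed by the $x^{\varphi(g)}$-translate of the lift of $h$. Hence $g\mapsto(\varphi(g),D_g)$ is a homomorphism $\pi_1(Y,o)\to\mathcal A$, and $\psi(g)=\operatorname{lk}(g,V)$.

Let $g_i$ be the loop that goes along short sides to $Z_i$, around $Z_i$, and back. The path through $Y$ that takes the long sides indexed by $W$ is homotopic to $g_W$ followed by the path of short sides. So the tests of type 1 give $\varphi(g_W)=0$ for $W\in\mathcal S$. Since $a_1-a_0=\pm V$, the tests of type 2 give $\psi(g_W)=0$ for $W\in\mathcal T$.

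**Claim 1.** *Let $W\in\mathcal R$ and $\sigma\in\{0,1\}$, or let $W=\{2\}$ and $\sigma=0$. Then $x^{\sigma\tau}D_{g_W}+x^{-\sigma\tau}\overline{D_{g_W}}$ is constant.*

**Proof.** Push the union of the cycles $b(\cdot,\cdot,\cdot)$ off itself by a small generic translation. For 1-cycles $c_1,c_2$ lying over this union, put $\langle c_1,c_2\rangle=\Lambda(c_1',c_2)$, where $c_1'$ is the pushed copy of $c_1$. This pairing is additive in each argument. It agrees with $\Lambda$ when one argument lies over $Y$ and the other over $V$.

If a cycle $b$ is split from $U$, then $b$ and its pushed copy lie in a ball that misses $U$. The lifts of this ball are disjoint. Thus $\eta(b):=\langle\tilde b,\tilde b\rangle$ is an integer, for any lift $\tilde b$ of $b$.

As $\varphi(g_W)=0$, the loop $g_W$ lifts from $\tilde o$ to a 1-cycle $\delta$. Let $c_\sigma$ be the lift of $b(\sigma,0,\emptyset)$ through $\tilde o$. The corresponding lift of $b(\sigma,\gamma,W)$ is
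$$c_\sigma+\gamma\,x^{-\sigma\tau}\widetilde V+\delta .$$
Expanding the pairing gives
$$\begin{aligned}
&\eta(b(\sigma,1,W))-\eta(b(\sigma,0,W))-\eta(b(\sigma,1,\emptyset))+\eta(b(\sigma,0,\emptyset))\\
&\qquad=\Lambda(\delta,x^{-\sigma\tau}\widetilde V)+\Lambda(x^{-\sigma\tau}\widetilde V,\delta)
=x^{\sigma\tau}D_{g_W}+x^{-\sigma\tau}\overline{D_{g_W}} .
\end{aligned}$$
All four cycles on the left are split from $U$, by the tests of types 3 and 4. $\square$

Let $W\in\mathcal R$ and $D=D_{g_W}$. As $\mathcal R\subseteq\mathcal T$, we have $D(1)=0$, so both constants in Claim 1 are zero. Eliminating $\overline D$ gives $(x^\tau-x^{-\tau})D=0$, and so $D=0$.

Therefore the images of $g_1,\dots,g_r$ solve the word system in $\mathcal A$. We have $\varphi(g_1)=\tau\ne0$ and $\psi(g_2)=\kappa\ne0$, and $D_{g_2}+\overline{D_{g_2}}$ is constant by Claim 1. So Lemma 1(b) applies. $\square$

Together with Fact 1, these two lemmas give the following.

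**Theorem 1.** *Satisfiability of test systems is undecidable.*

### 2.3 Selecting a pair by disjoint paths

Given a graph with distinct terminals $y_1,y_1',\dots,y_p,y_p'$, a *linkage* is a family of disjoint paths joining $y_a$ to $y'_a$ for $1\le a\le p$. The gadget below is of the kind used in hardness proofs for disjoint paths [17].

**Lemma 4.** *From a test system with $e=y_1y_1'$ and $f=y_2y_2'$, one can compute a graph $C$ that contains a subdivision of $H-\{e,f\}$ and has $p\ge3$ terminal pairs, such that the following holds. The pairs that occur as the first two paths of a linkage in $C$ are exactly the subdivided pairs $(a-e,b-f)$, where $(a,b)$ is a test.*

**Proof.** For each test $i$ and each edge $g$ of $H$ not used by that test, put a subdivision vertex $x_{i,g}$ on $g$. Add a new vertex $r_{i,g}$, and a new terminal pair whose two vertices are both adjacent exactly to $x_{i,g}$ and $r_{i,g}$. Add one more terminal pair and join it, for each $i$, by a path $R_i$ whose inner vertices are the $r_{i,g}$.

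No path of a linkage visits a terminal of another path. So the last pair is joined by some $R_i$, and the pair belonging to $(i,g)$ must then use $x_{i,g}$. The first two paths stay in the subdivision of $H-\{e,f\}$ and can traverse only edges of test $i$. This determines them.

Conversely, given a test $i$, route these paths as just described, and route the pairs belonging to $(j,g)$ with $j\neq i$ through $r_{j,g}$. $\square$

### 2.4 The reduction for arbitrary families of cycles

Fix a test system with $\theta$ tests, and let $C$ and $p$ be as in Lemma 4. Put
$$\pi_a=a(p+1)\quad(1\le a\le p),\qquad M=\pi_p,\qquad m_0=(2M+5)^2+|V(C)| .$$
Let $m\ge m_0$, and let $L=(\beta\theta m^2)^{16}$, with $\beta$ from Fact 3.

The graph $G_m$ has $m$ *strands*, and a *junction* $\{i,j\}$ for every two of them. A junction is a chain of $L$ copies of $K_{10}$. In each copy, four vertices serve as an entry and an exit for each of the two strands, and the other six induce a $K_6$. Each exit is joined by an edge to the entry of the same strand in the next copy. There is one exception: the junction $\{\pi_1,\pi_2\}$ consists of two nonadjacent vertices, one for each strand.

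Strand $i$ visits the junctions $\{i,j\}$ in increasing order of $j$, with one edge from each junction to the next. A *return edge* leads from its last junction back to its first. The strands $\pi_1,\dots,\pi_p$ are *special*. We add a copy of $C$, and replace the return edge of strand $\pi_a$ by an edge from its last junction to $y_a$ and an edge from $y_a'$ to its first junction. This completes $G_m$.

**Lemma 5.** *If the test system is not satisfiable, then $\mathbf{link}(G_m)\ge m$.*

**Proof.** Fix an embedding of $G_m$. In each designated $K_6$, take the two triangles given by Fact 2 and assign one to each strand of the junction. Fix an edge of each triangle. Route the strand from its entry to one end of this edge, then to the other end, and then to its exit. An independent random bit decides whether it uses the fixed edge or the other two edges of the triangle.

For each test, fix a linkage of $C$ that realizes it. This linkage and the routes form disjoint cycles $X_1,\dots,X_m$. By bilinearity, $\operatorname{lk}(X_i,X_j)$ is a multilinear polynomial of degree at most two in the bits. Unless $\{i,j\}=\{\pi_1,\pi_2\}$, the junction $\{i,j\}$ contributes $L$ disjoint quadratic monomials with odd coefficients. By Fact 3, the polynomial vanishes with probability at most $1/(\theta m^2)$.

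Hence one choice of the bits makes all these linking numbers nonzero, for all tests at once. For this choice, the parts of $X_{\pi_1}$ and $X_{\pi_2}$ outside $C$ do not depend on the test. Regarding them as $e$ and $f$, we obtain an embedding of $H$. Some test is linked in this embedding, and for that test the cycles $X_1,\dots,X_m$ are pairwise linked. $\square$

**Lemma 6.** *If the test system is satisfiable, then $\mathbf{link}(G_m)<m$.*

**Proof.** We first describe the embedding. In a horizontal rectangle with abscissa $0\le\xi\le m$, draw strand $i$ along the graph of $\xi\mapsto2i\xi-i^2$. Strands $i$ and $j$ meet at abscissa $(i+j)/2$, and we place their junction in a small ball at this point. Its copies of $K_{10}$ occupy successive disjoint ranges of $\xi$, and the edges between them are monotone in $\xi$. At the exceptional junction, strand $\pi_1$ passes over strand $\pi_2$.

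The strands have opposite orders on the left and right sides of the rectangle. Join these sides by a band that carries the return edges and lies in the horizontal plane, except for one half twist. In the twist, strand $i$ passes over strand $j$ whenever $i<j$. The rectangle and the band form a Möbius band. Between the twist and the left side of the rectangle, place a thin box $N$ slightly above the band, across strands $1,\dots,M$. The special strands rise into $N$, and the others among these pass below it.

We now embed $C$ in $N$. Taken straight through their junctions, strands $\pi_1$ and $\pi_2$ have simple projections, and the first passes over the second at both their crossings. So they form a trivial two-string tangle in the ball complementary to $N$. Take an embedding of $H$ in which all tests are split. A thin ball around an arc joining the midpoints of $e$ and $f$, and otherwise avoiding $H$, also meets $H$ in a trivial two-string tangle. A homeomorphism between these two tangles, matching their ends, extends to $S^3$ and carries the rest of $H$ into $N$. Embed the remaining parts of $C$, and their connections to the special strands, arbitrarily in $N$. This ensures that

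$$\text{the first two paths of any linkage, closed up along the straight strands }\pi_1,\pi_2,\text{ are split.} \tag{4}$$

Suppose, for a contradiction, that this embedding contains $m$ disjoint, pairwise linked cycles. We call them *members*.

Let $S$ be the graph obtained by shrinking each junction to a vertex, and shrinking $N$, together with the pieces of strands below it, to a vertex $\Omega$. Then $S$ is drawn without crossings on the Möbius band, and $G_m$ lies in a thickening of the band, over a small neighborhood of $S$. Each member has a *trace* in $S$, which is a closed trail or a single vertex. The traces are edge-disjoint. Call a member *local* if every closed walk in its trace is contractible in the Möbius band.

**Claim 2.** *The trace of a local member meets the trace of every other member.*

**Proof.** Suppose that $X$ is local and that the trace of $X'$ is disjoint from that of $X$. Each boundary curve of a small neighborhood of the trace of $X$ is contractible, so it bounds a disk in the band. One of these disks contains exactly one of the two traces. Thickening it gives a ball whose boundary separates $X$ from $X'$. $\square$

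**Claim 3.** *Every trace contains an edge.*

**Proof.** If a trace is a single vertex $v$, then all traces contain $v$, by Claim 2. If $v=\Omega$, this gives $m\le|V(C)|+M$, which is false. If $v$ is a junction, then at most two members leave it. The members inside it are pairwise linked, so their ranges of $\xi$ pairwise intersect and have a common point. They therefore all meet the same copy of $K_{10}$. Thus $m\le12$, which is also false. $\square$

**Claim 4.** *No member is local.*

**Proof.** For $M\le h\le m-M$, define a *cut* $\Gamma_h$ of $m$ edges. On strand $i$, it contains the edge from the last junction $\{i,j\}$ with $j\le h$ to the first one with $j>h$. There are $q=m-2M+1$ cuts.

Assign to each junction the number of its indices that exceed $h$, and assign $0$ to $\Omega$. Along a strand, this number increases by one on $\Gamma_h$, decreases by one at the twist, and is otherwise unchanged. So the signed number of times that a closed walk crosses $\Gamma_h$ is its winding number around the band. Hence a nonlocal member meets every cut, and a local member meets every cut an even number of times.

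Define the *length* of a member $X$ as $\sum_h|E(X)\cap\Gamma_h|$. The $m$ lengths sum to at most $mq$, and nonlocal members have length at least $q$. Suppose that there is a local member, and let $X$ be a shortest one, of length $\ell$. Then $\ell\le q$, and every member has length at least $\ell$.

View $\Gamma_h$ as lying between $h$ and $h+1$ in the cyclically ordered set $\{1,\dots,m\}$. The cuts divide this set into $q$ *blocks*, one of size $2M$ and the others of size one. Represent the junction $\{i,j\}$ by two tokens, placed in the blocks of $i$ and $j$. Represent $\Omega$ by two tokens in the large block. Traversing an edge of $S$ moves one token across exactly the cuts that contain this edge.

As we follow $X$, the tokens sweep out two cyclic intervals $I,J$ of blocks. If these share a block, replace both by their union. Since $X$ meets at most $\ell/2$ cuts, $I\cup J$ has at most $\ell/2+2$ blocks. The number $t$ of indices in these blocks therefore satisfies
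$$t\le \ell/2+2M+1 .$$
Let $Q$ be the set of vertices of $S$ with one token in $I$ and the other in $J$. It contains the trace of $X$, so every trace meets $Q$, by Claim 2. At most $t$ strands meet $Q$. Along each of them, one token stays fixed while the other goes once around. So each meets $Q$ in at most $t$ cyclically consecutive vertices.

If $\ell<8$, then $t\le2M+4$, and at most $t(t+1)<m$ edges have an end in $Q$. By Claim 3 every member uses such an edge, a contradiction.

Now let $\ell\ge8$. At most $2t$ edges leave $Q$, so at most $t$ members do. An edge inside $Q$ belongs only to cuts whose two adjacent blocks are in $I\cup J$. There are at most $\ell/2+2\le3\ell/4$ such cuts, and each has at most $t$ edges inside $Q$. As every member has length at least $\ell$, at most $3t/4$ members stay inside $Q$. Consequently,
$$m\le\frac{7t}4\le\frac74\Big(\frac m2+M+\frac32\Big).$$
This gives $m\le14M+21<m_0$, a contradiction. $\square$

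By Claim 4, every member passes through the twist. Only $m$ edges do so, and thus each member contains exactly one of them. Let $X_i$ be the member that passes through the twist on strand $i$.

Cutting the band at the twist turns the members into $m$ paths along a strip. A cross-section of the strip that avoids the vertices of $S$ meets exactly $m$ edges, so each path crosses it exactly once. In particular, the traces are monotone in the rectangle, and each junction is visited by exactly two members. The member $X_{\pi_a}$ enters $C$ at $y_a$ and leaves it at some $y'_{a'}$, where $a\mapsto a'$ is a permutation. The other members avoid $C$.

**Claim 5.** *This permutation is the identity.*

**Proof.** Otherwise $a'>a$ for some $a$. Put $i=\pi_a$ and $i'=\pi_{a'}$. The member $X_i$ enters the rectangle on strand $i'$ and leaves it on strand $i$. The index sums of its junctions increase strictly, from at least $i'+1$ to at most $i+m$. So it visits at most $m-(i'-i)\le m-p-1$ junctions. There are $m-p$ nonspecial strands, and hence some nonspecial $z$ is such that $X_z$ shares no junction with $X_i$.

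The traces of $X_i$ and $X_z$ are disjoint in the rectangle, so they appear in the same order on both sides. As the order of the strands is reversed, this forces $i<z<i'$. The vertical projections of $X_i$ and $X_z$ meet only at the twist and at $N$, and $X_i$ is above $X_z$ in both places. Translating $X_i$ upwards shows that they are split, a contradiction. $\square$

Now every $X_i$ enters and leaves the rectangle on strand $i$. Any two members exchange their order, so they share a junction. There are exactly $\binom m2$ junctions, each visited by two members. Hence any two members share exactly one junction, and they cross there. It follows that $X_i$ follows strand $i$ throughout.

By Claim 5, the members $X_{\pi_1},\dots,X_{\pi_p}$ induce a linkage in $C$. The link $X_{\pi_1}\cup X_{\pi_2}$ differs from the split link in (4) only inside balls around ordinary junctions. Each of these balls meets the link in at most one arc. So the difference consists of local knots tied in the components, and the link is still split. This contradicts the choice of the members. $\square$

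**The reduction itself.** Given $\Sigma$, compute the word system of Lemma 1, the test system of Subsection 2.2, the graph $C$ of Lemma 4, and the graph $G_m$. Lemmas 2, 3, 5, and 6, together with Fact 1, give our main result.

**Theorem 2.** *From a Diophantine system $\Sigma$ one can compute an integer $m_0$ and, for each $m\ge m_0$, a graph $G_m$ such that $\mathbf{link}(G_m)\le m-1$ if and only if $\Sigma$ has a solution in integers. In particular, Linking Number is undecidable.*

Since minor containment is decidable, we obtain the following.

**Corollary 1.** *Linking Number is nonuniformly fixed-parameter tractable, but has no uniform FPT- or XP-algorithm. The finite set of minor obstructions for $\mathbf{link}(G)\le k$ cannot be computed from $k$.*

The freedom to choose $m$ also gives a statement about individual values of the parameter.

**Corollary 2.** *If ZFC is consistent, then there is an integer $k_0$ such that, for every $k\ge k_0$, no algorithm that decides whether $\mathbf{link}(G)\le k$ can be proved in ZFC to do so.*

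**Proof.** There is an unsolvable system $\Sigma$ whose unsolvability is not provable in ZFC. Otherwise, searching in parallel for a solution and for such a proof would contradict Fact 1. Let $k_0=m_0-1$ for this system, and let $k\ge k_0$.

By Theorem 2, a correct algorithm for $k$ rejects $G_{k+1}$, and ZFC can verify this finite computation. If ZFC proved the algorithm correct, it would prove that $\mathbf{link}(G_{k+1})>k$. Since Theorem 2 is proved in ZFC, it would then prove that $\Sigma$ is unsolvable. $\square$

## References

[1] I. Adler, M. Grohe, and S. Kreutzer. Computing excluded minors. *SODA*, 2008.

[2] M. Borodzik and S. Friedl. On the algebraic unknotting number. arXiv:1308.6105.

[3] J. R. Büchi and S. Senger. Definability in the existential theory of concatenation and undecidable extensions of this theory. *Z. Math. Logik Grundlag. Math.* 34, 1988.

[4] L. Ciobanu and A. Garreta. Group equations with abelian predicates. arXiv:2204.13946.

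[5] N. Cohen, D. Gonçalves, E. J. Kim, C. Paul, I. Sau, D. M. Thilikos, and M. Weller. A polynomial-time algorithm for outerplanar diameter improvement. arXiv:1403.5702.

[6] A. Conway, L. Piccirillo, and M. Powell. 4-manifolds with boundary and fundamental group $\mathbb Z$. arXiv:2205.12774.

[7] J. H. Conway and C. McA. Gordon. Knots and links in spatial graphs. *J. Graph Theory* 7, 1983.

[8] B. Courcelle, R. G. Downey, and M. R. Fellows. A note on the computability of graph minor obstruction sets for monadic second order ideals. *J. Universal Computer Science* 3, 1997.

[9] M. Cygan, F. V. Fomin, Ł. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, and S. Saurabh. *Parameterized Algorithms*. Springer, 2015.

[10] R. Dong. Linear equations with monomial constraints and decision problems in abelian-by-cyclic groups. arXiv:2406.08480.

[11] R. G. Downey and M. R. Fellows. *Parameterized Complexity*. Springer, 1999.

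[12] M. R. Fellows and M. A. Langston. Nonconstructive tools for proving polynomial-time decidability. *J. ACM* 35, 1988.

[13] M. R. Fellows and M. A. Langston. On search, decision and the efficiency of polynomial-time algorithms. *STOC*, 1989.

[14] E. Flapan, B. Mellor, and R. Naimi. Intrinsic linking and knotting are arbitrarily complex. *Fund. Math.* 201, 2008.

[15] S. Kojima and M. Yamasaki. Some new invariants of links. *Invent. Math.* 54, 1979.

[16] D. Lokshtanov, M. de Oliveira Oliveira, and S. Saurabh. A strongly-uniform slicewise polynomial-time algorithm for the embedded planar diameter improvement problem. *IPEC*, 2018.

[17] J. F. Lynch. The equivalence of theorem proving and the interconnection problem. *ACM SIGDA Newsletter* 5, 1975.

[18] Yu. V. Matiyasevich. Enumerable sets are Diophantine. *Soviet Math. Dokl.* 11, 1970.

[19] A. Razborov and E. Viola. Real advantage. *ACM Trans. Comput. Theory* 5, 2013. Restated as Theorem 1.3 in R. Meka, O. Nguyen, and V. Vu, arXiv:1507.00829.

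[20] N. Robertson and P. D. Seymour. Graph Minors XIII and XX. *J. Combin. Theory Ser. B* 63, 1995, and 92, 2004.

[21] N. Robertson, P. D. Seymour, and R. Thomas. Sachs' linkless embedding conjecture. *J. Combin. Theory Ser. B* 64, 1995.

[22] H. Sachs. On a spatial analogue of Kuratowski's theorem on planar graphs: an open problem. *Lecture Notes in Math.* 1018, 1983.
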